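\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\PV}{\mathbb{P}V}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Emb}{\mathsf{Emb}}
\newcommand{\Diff}{\mathsf{Diff}}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\qs}{\mathsf{qs}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Pin}{\mathrm{Pin}^+}

\title{Families of Knots in 4-Manifolds and Exotic Smooth Structures}
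\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the homotopy type of the space of knots in a 4-manifold can depend on the smooth structure. Let $\K(M)$ be the space of smooth circles in $M$, without parametrization or orientation. Let $Q$ be one of the exotic projective spaces of Cappell and Shaneson, which are homeomorphic to $\RP^4$. We prove that the mod 2 cohomology rings of $\K(Q)$ and $\K(\RP^4)$ are not isomorphic. The difference is a quadratic relation in degree 4, which comes from counting quadrisecants in families of short arcs. Earlier results of Arone and Szymik and of Knudsen and Kupers, on Viro's question of whether spaces of knots see smooth structures, were negative.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected smooth 4-manifold and $S^1=\R/2\pi\Z$. Cohomology has coefficients in $\F_2$ unless other coefficients are shown.

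\begin{defn}
The \emph{space of knots} $\K(M)=\Emb(S^1,M)/\Diff(S^1)$ is the space of smooth submanifolds of $M$ diffeomorphic to a circle, with the $C^\infty$ topology.
\end{defn}

\begin{defn}
A smooth manifold $Q$ is of \emph{Cappell--Shaneson type} if it is homeomorphic to $\RP^4$ and is not $\Pin$ bordant to $\RP^4$ for any choice of $\Pin$ structures.
\end{defn}

Such manifolds exist. The fake projective spaces of \cite{CS} are homeomorphic to $\RP^4$ by Freedman's work \cite{R,HKT}. They represent $\pm9$ in $\Omega_4^{\Pin}\cong\Z/16$, while $\RP^4$ represents $\pm1$ \cite{St,KT}.

Families of arcs and circles have become a basic tool in 4-dimensional topology. Budney and Gabai \cite{BG} use them to detect diffeomorphisms of $S^1\times B^3$. Sridhar-Shapiro \cite{Sr} studies 3-parameter families through the maps they induce on configuration spaces, and asks for intersection invariants of such families. See \cite{Ko} for a survey.

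Behind this work is the question of how much of a smooth 4-manifold its knots can see. Viro \cite{V} asked whether the algebraic topology of the space of knots is sensitive to the smooth structure, with simply connected manifolds in mind. Arone and Szymik \cite{AS} showed that $\pi_0$ and $\pi_1$ of $\Emb(S^1,M)$ depend only on the homeomorphism type of $M$. Knudsen and Kupers \cite{KnK} used embedding calculus to show that the same holds for the whole homotopy type when $M$ is simply connected. To our knowledge, no two homeomorphic 4-manifolds have been distinguished by their spaces of knots. We give such a pair.

\begin{thm}\label{thm:main}
If $Q$ is of Cappell--Shaneson type, then $H^*(\K(Q))$ and $H^*(\K(\RP^4))$ are not isomorphic as graded rings. In particular, $\K(Q)$ and $\K(\RP^4)$ are not homotopy equivalent.
\end{thm}

The difference is explicit. Let $\K_1$ be the component of knots that are not null homotopic. It carries classes $w_1\in H^1$ and $w_2\in H^2$, defined in Section~\ref{sub:knots}. The class $w_1$ is the only nonzero element of $H^1(\K_1)$.

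\begin{thm}\label{thm:relation}
Consider the equations
\begin{equation}\label{eq:system}
a^2+w_1^2a+w_1^4=0,\qquad v^2+av+w_1^2a=0
\end{equation}
in unknowns $a,v\in H^2(\K_1)$. For a manifold of Cappell--Shaneson type they have a solution, with $a=w_2$. For $\RP^4$ they have no solution.
\end{thm}

The proof starts from a homeomorphism $h\colon Q\to\RP^4$. It carries short smooth arcs in $Q$ to topological arcs in $\RP^4$, and these can meet a projective line in four points. In Section~\ref{sec:construction} we count such quadrisecants to get a twisted stable cohomotopy class $\delta$ on the bundle of tangent lines of $Q$. In Section~\ref{sec:null} we show that $\delta$ vanishes on the tangent lines of any family of knots in $\K_1(Q)$, by letting a short arc grow until it fills the knot. In Section~\ref{sec:nontrivial} we show that $\delta$ is nevertheless nonzero. The class $v$ is extracted from the null homotopy in Section~\ref{sec:relation}.

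Several ideas are borrowed. Quadrisecants were introduced into embedding calculus by Budney, Conant, Scannell and Sinha \cite{BCSS}, and Budney \cite{B} used them for families of arcs. The link between our count and $p_1$ parallels Haefliger's description \cite{H} of knotted 3-spheres in $S^6$. Proposition~\ref{prop:triangles} is a geometric form of the hexagon relation for associators. The squaring construction in Lemma~\ref{lem:square} is the one behind the geometric Hopf invariant \cite{CR}. Krannich and Kupers \cite{KrK} used configuration spaces to detect exotic spheres in high dimensions.

It matters that our knots are unoriented. We do not decide whether $\Emb(S^1,Q)$ and $\Emb(S^1,\RP^4)$ are homotopy equivalent when the action of $\Diff(S^1)$ is forgotten.

\section{Background}

\subsection{Spaces of knots in projective spaces}\label{sub:knots}

Let $P$ be a smooth manifold homeomorphic to $\RP^4$, with a Riemannian metric. Let $\tilde P$ be its double cover, $\iota$ the deck transformation, and $x$ the generator of $H^1(P)$. Homotopic knots in a 4-manifold are isotopic. So $\K(P)$ has two components: $\K_0(P)$, the null homotopic knots, and $\K_1(P)$.

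Let $\tilde\K$ be the space of smooth embeddings $\kappa\colon S^1\to\tilde P$ with $\kappa(\theta+\pi)=\iota\kappa(\theta)$. Those of constant speed form a deformation retract of $\tilde\K$ and a principal $O(2)$-bundle over $\K_1(P)$. Let $\gamma$ be the associated plane bundle and put $w_i=w_i(\gamma)$.

The universal knot $\U=\{(K,y): K\in\K_1(P),\ y\in K\}$ is the projective bundle of $\gamma$. Its tautological double cover is pulled back from $\tilde P\to P$. So $H^*(\U)$ is free over $H^*(\K_1(P))$ on $1$ and $x$, and $x^2=w_1x+w_2$. The line bundle tangent to the knots has first Stiefel--Whitney class $w_1$. Multiplying by $x$ repeatedly gives
\begin{equation}\label{eq:powers}
\begin{gathered}
x^3=(w_1^2+w_2)x+w_1w_2,\qquad x^4=w_1^3x+w_1^2w_2+w_2^2,\\
x^5=(w_1^4+w_1^2w_2+w_2^2)x+w_1^3w_2 .
\end{gathered}
\end{equation}
Since $x^5=0$ on $P$, we get
\begin{equation}\label{eq:first}
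w_1^4+w_1^2w_2+w_2^2=0 .
\end{equation}

The projective lines in $\RP^4$ form a subspace $\Gr=\Gr_2(\R^5)$ of $\K_1(\RP^4)$. On it $\gamma$ is the tautological bundle, and
\begin{equation}\label{eq:Gr}
H^*(\Gr)=\F_2[w_1,w_2]/(w_1^4+w_1^2w_2+w_2^2,\ w_1^3w_2).
\end{equation}

\begin{lem}\label{lem:H1}
$H^1(\K_1(P))$ has dimension $1$ and is spanned by $w_1$. The space $H^1(\K_0(P))$ has dimension at least $2$.
\end{lem}

\begin{proof}
For the first claim it suffices to show that $\tilde\K$ is simply connected. We use the general position argument that underlies the Dax invariant \cite{D,Ko}. The space of all smooth maps with $\kappa(\theta+\pi)=\iota\kappa(\theta)$ fibres over $\tilde P\simeq S^4$ with fibre equivalent to $\Omega S^4$, so it is simply connected. A generic disc in it leaves $\tilde\K$ at finitely many points. Each is an immersion whose image in $P$ has one double point, with distinct tangents. So $\pi_1\tilde\K$ is normally generated by the meridians of the stratum of these immersions.

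Such an immersion is specified by parameters $s,t$ with $0<t-s<\pi$ and a generic map with $\kappa(s)=\kappa(t)$. As $\tilde P$ is simply connected, the stratum is connected. We may therefore check a single meridian, at a small kink. The kink has the local model
\[
\theta\mapsto(\theta^2,\ \theta^3-c_0\theta,\ c_1\theta,\ c_2\theta),
\]
which fails to be an embedding exactly on the half-line $c_1=c_2=0$, $c_0\geq0$. The complement of this half-line in $\R^3$ is contractible, so the meridian is trivial.

The space $\K_0(P)$ has two double covers, given by orienting the knot and by lifting it to $\tilde P$. Turning over a small circle is detected by the first and not the second. Carrying a small circle around an essential loop is detected by the second. So the two classes are independent.
\end{proof}

\subsection{Counting zeros in families}\label{sub:zeros}

Let $X$ be a finite complex with a virtual vector bundle $\xi$. We write $\omega^i(X;\xi)$ for the stable cohomotopy of the Thom spectrum $X^{-\xi}$. Thus $\omega^0(X;\xi)$ consists of fibrewise stable maps $S^0\to S^\xi$ up to homotopy.

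Let $E\to X$ be a bundle of open discs, identified with a vector bundle $\zeta$, and let $\eta$ be a vector bundle on $X$. Suppose $\sigma$ is a continuous section of $\eta$ over an open subset of $E$, with compact zero set. The Pontryagin--Thom collapse gives a fibrewise map $S^\zeta\to S^\eta$, and so a class $[\sigma]\in\omega^0(X;\eta-\zeta)$. We use the following standard properties \cite{CJ}.

\begin{enumerate}
\item[(Z1)] The class is natural in $X$. It depends only on $\sigma$ near its zeros, and it is unchanged by homotopies with compact zero set. If there are no zeros over a subcomplex $A$, it lifts to $\omega^0(X,A;\eta-\zeta)$.
\item[(Z2)] Suppose $\sigma$ has compact zero set on an open subset of a bundle of closed discs, and its zeros on the fibrewise boundary lie in finitely many disjoint open discs. Then the classes of those discs sum to zero, after their twistings are identified using the outward normal. Two discs that are exchanged by monodromy contribute a transfer from the corresponding double cover of $X$.
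\item[(Z3)] If $\eta-\zeta$ is oriented of rank $n$, the Hurewicz image of $[\sigma]$ in $H^n(X;\Z)$ is the algebraic count of zeros.
\end{enumerate}

We will only need the first two homotopy groups of the sphere spectrum. Let $\bar\omega$ be the theory obtained by replacing the sphere spectrum by its Postnikov truncation in degrees $0$ and $1$. A bar over a class denotes its image in this theory. Suppose $\xi$ is oriented of rank 4, and put
\[
\Theta z=\Sq^2z+w_2(\xi)z .
\]
This is the operation $\Sq^2$ on the Thom spectrum. There is an exact sequence, also for pairs,
\begin{equation}\label{eq:exact}
\bar\omega^{-1}(X;\xi)\to H^3(X;\Z)\xrightarrow{\Theta}H^5(X)\to\bar\omega^0(X;\xi)\to H^4(X;\Z)\xrightarrow{\Theta}H^6(X).
\end{equation}
The $k$-invariant joining the first and second stable stems is also $\Sq^2$. This gives one more property.

\begin{enumerate}
\item[(Z4)] If $\alpha\in\omega^0(X,A;\xi)$ has Hurewicz image zero, then $\bar\alpha$ is the image of some $z\in H^5(X,A)$ with $\Theta z=0$.
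\end{enumerate}

\subsection{Homeomorphisms at small scales}\label{sub:homeo}

From now on $Q$ is of Cappell--Shaneson type and $h\colon Q\to\RP^4$ is a homeomorphism. We use $h$ to identify both manifolds with one space $B$, whose skeleta are $B^k=\RP^k$. Put $V=TQ$ and $V'=T\RP^4$. These are Euclidean bundles over $B$, and both have total Stiefel--Whitney class $(1+x)^5=1+x+x^4$.

Each point of $\RP^4$ is the centre of an affine chart. We identify the chart with the tangent space there, so that projective lines become straight lines. Fix a small $\epsilon>0$. For $y\in B$ let $D_y\subset V_y$ be the open ball of radius 2, and define
\[
h_y\colon D_y\to V'_y,\qquad h_y(a)=h(\exp_y(\epsilon a)).
\]
This is a continuous family of topological embeddings.

By Kister's theorem \cite{Ki}, the space of such embeddings of a ball is weakly equivalent, by restriction, to the group $\Top(4)$ of homeomorphisms of $\R^4$. By Quinn's theorem, $\pi_j(\Top(4),O(4))=0$ for $j\leq2$ \cite[Theorem 8.7A]{FQ}. So the family $(h_y)$ can be deformed to one that consists of linear isometries over $B^2$.

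\begin{defn}
The \emph{direction map} of an embedding $f$ of the ball is the odd map of unit spheres
\[
g_f(u)=\frac{f(u/2)-f(-u/2)}{|f(u/2)-f(-u/2)|}.
\]
We write $g\colon S(V)\to S(V')$ for the fibrewise map given by the $h_y$.
\end{defn}

Moving the point $-u/2$ to the origin shows that $g$ is the fibre homotopy equivalence underlying the isomorphism of tangent microbundles given by $h$. So the pair $(V-V',g)$ represents the smooth normal invariant of $h$ in $[B,G/O]$, up to sign.

\begin{lem}\label{lem:normal}
The class of $(V-V',g)$ in $[B,G/O]$ is nonzero.
\end{lem}

\begin{proof}
Otherwise $h$ is smoothly normally bordant to the identity of $\RP^4$. The stable tangent bundle of a normal bordism is pulled back from that of $\RP^4$, so it has a $\Pin$ structure. This contradicts the assumption on $Q$.
\end{proof}

\section{Construction of $\delta$}\label{sec:construction}

\subsection{Quadrisecants of arcs}

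Let $\lambda\colon[-1,1]\to\RP^4$ be continuous and injective. Lift it to $S^4\subset\R^5$, and call the lift $\lambda$ too. Put $p=\lambda(-1)$ and $q=\lambda(1)$. These span a plane $\Pi$, and we put $W=\Pi^\perp$. The points $p,q,-p,-q$ cut the great circle in $\Pi$ into four open arcs. Let $R_p$ be the arc between $-q$ and $p$, and let $R_q$ be the arc between $q$ and $-p$.

\begin{defn}
A \emph{quadrisecant} of $\lambda$ is a pair $(s,t)$ with $-1<s<t<1$ such that $\lambda(s)\in R_q$ and $\lambda(t)\in R_p$.
\end{defn}

In words, the arc first crosses its own chord line beyond its end, and later crosses it behind its start.

The quadrisecants form a compact set, also in compact families. To see this, take a limit $(s,t)$ of quadrisecants. Then $\lambda(s)$ and $\lambda(t)$ lie in the closures of $R_q$ and $R_p$. These closures are disjoint and contain $q$ and $p$ respectively. So $s\neq t$, $s\neq-1$ and $t\neq1$. The interior of the lift misses $\pm p$ and $\pm q$ because $\lambda$ is injective in $\RP^4$. So the limit is a quadrisecant.

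Consider the pairs $s<t$ for which the projections of $\lambda(s)$ and $\lambda(t)$ to $\Pi$ lie in the open cones over $R_q$ and $R_p$. On this open set, the quadrisecants are the zeros of
\[
\sigma(s,t)=(\lambda(s)_W,\lambda(t)_W)\in W\oplus W,
\]
where the subscript denotes orthogonal projection.

Now take a family of unoriented arcs over a finite complex $X$. This means a family of arcs over a double cover of $X$, such that the deck transformation reverses the parametrization. Let $\ell$ be the line bundle associated with the cover. The spaces $W$ form a bundle on $X$, namely the normal space in $\RP^4$ to the chord from $p$ to $q$. Reversal sends $(s,t)$ to $(-t,-s)$ and exchanges the two components of $\sigma$. So Section~\ref{sub:zeros} gives a class
\[
\qs(\lambda)\in\omega^0\big(X;(W-1)\otimes(1+\ell)\big).
\]
By (Z1), it is invariant under deformations through injective arcs.

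\subsection{Defining $\delta$}

Let $\PV\to B$ be the bundle of lines in $V$. We write $\ell$ both for its tautological line bundle and for the first Stiefel--Whitney class of that bundle. Then
\begin{equation}\label{eq:PV}
H^*(\PV)=\F_2[x,\ell]/(x^5,\ \ell^4+x\ell^3+x^4).
\end{equation}

\begin{defn}
$\delta$ is the class $\qs$ of the family of unoriented arcs $t\mapsto h_y(tu/2)$, indexed by the points $(y,\pm u)$ of $\PV$.
\end{defn}

In the affine chart, $R_p$ and $R_q$ are the two rays that extend the segment from $p$ to $q$, and $W$ is identified with $V'/\R(q-p)$. In this form the definition applies to any family of embeddings $D_y\to V'_y$, and it is invariant under deformation of the family. Since $V'\cong W\oplus\ell$, we have
\[
\delta\in\omega^0(\PV;\xi),\qquad \xi=(V'-2)\otimes(1+\ell).
\]
The bundle $\xi$ has rank 4 and $w(\xi)=(1+x)^5(1+x+\ell)^5(1+\ell)^{-3}$. Therefore
\begin{equation}\label{eq:w2}
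w_1(\xi)=0,\qquad w_2(\xi)=x^2+x\ell+\ell^2 .
\end{equation}

\begin{lem}\label{lem:twovalues}
Either $\bar\delta=0$, or $\bar\delta$ is the image of $x^3\ell^2+x^4\ell\in H^5(\PV)$ in the sequence \eqref{eq:exact}.
\end{lem}

\begin{proof}
Deform $(h_y)$ to be linear over $B^2$. Straight segments have no quadrisecants, so $\delta$ lifts to the pair $(\PV,\PV|_{B^2})$. The mod 2 cohomology of this pair is the ideal $(x^3)$ in \eqref{eq:PV}.

Since $H^1(\RP^3;\Z)=0$, the Serre spectral sequence shows that $H^4(\PV,\PV|_{B^2};\Z)$ is generated by $H^4(B,B^2;\Z)=\Z/2$. The generator reduces to $x^4$, and $\Theta(x^4)=x^4\ell^2\neq0$. So the Hurewicz image of the lift is zero.

By (Z4), $\bar\delta$ is the image of a combination $z$ of $x^3\ell^2$ and $x^4\ell$ with $\Theta z=0$. From \eqref{eq:PV} and \eqref{eq:w2} we find
\[
\Theta(x^3\ell^2)=x^4\ell^3=\Theta(x^4\ell),
\]
and $x^4\ell^3\neq0$. So $z$ is $0$ or $x^3\ell^2+x^4\ell$.
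\end{proof}

\section{$\delta$ is Null Homotopic on Families of Knots}\label{sec:null}

Let $Z$ be a finite complex with a map to $\K_1(Q)$, and let $\U_Z\to Z$ be the pullback of the universal knot. Taking tangent lines gives a map $\tau\colon\U_Z\to\PV$, with $\tau^*x=x$ and $\tau^*\ell=w_1$.

\begin{prop}\label{prop:null}
$\tau^*\delta=0$.
\end{prop}

\begin{proof}
Given a knot $K$ and a point $y\in K$, choose a constant speed parametrization $\kappa\in\tilde\K$ of the lift of $K$, with $\kappa(0)$ over $y$. Let $\tilde h\colon\tilde Q\to S^4$ be a lift of $h$. For $0<r<\pi/2$ put
\[
\lambda_r(t)=\tilde h\kappa(rt),\qquad -1\leq t\leq1 .
\]
Its image in $\RP^4$ is an injective arc that is independent of the choice of $\kappa$, up to reversal. So we have a family of unoriented arcs over $\U_Z\times(0,\pi/2)$. Whether $\qs(\lambda_r)$ vanishes does not depend on $r$.

Suppose $r$ is small. Rescaling in the exponential chart at $y$ deforms the subarc of $K$, through embedded arcs, to the geodesic segment tangent to it. Hence $\qs(\lambda_r)=\tau^*\delta$.

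Now let $r$ tend to $\pi/2$. The endpoints of $R_p$ are $\tilde h\kappa(-r)$ and $\tilde h\kappa(r-\pi)$, so $R_p$ shrinks to the point $\tilde h\kappa(-\pi/2)$. Likewise $R_q$ shrinks to $\tilde h\kappa(\pi/2)$. The map $\tilde h\kappa$ is injective on $[-\pi/2,\pi/2]$, and $\U_Z$ is compact. So for $r$ near $\pi/2$, uniformly over $\U_Z$, the condition $\lambda_r(t)\in R_p$ forces $t<0$ and the condition $\lambda_r(s)\in R_q$ forces $s>0$. A quadrisecant has $s<t$, so there are none, and $\qs(\lambda_r)=0$.
\end{proof}

\section{$\delta$ is Nontrivial}\label{sec:nontrivial}

This section proves the following.

\begin{thm}\label{thm:nontrivial}
$\bar\delta\neq0$.
\end{thm}

We first pass from $\delta$ to a class $\Psi(g)$ that depends only on the direction map. We then concentrate $\Psi(g)$ on the top cell of $B$ and show that it has degree $2$ modulo $4$ there. Finally we show that a class of this kind can vanish only if its degree is divisible by $4$.

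\subsection{From arcs to directions}

We need a symmetric way to count coincidences of three directions. Let $d_1,d_2,d_3$ be nonzero vectors in $V'$, depending on a point of some space $E$. Call a point of $E$ a \emph{coincidence} if the three vectors are positive multiples of one another there. Let $\Delta$ be the open 2-simplex of weights $(r_1,r_2,r_3)$. The coincidences correspond bijectively to the zeros of the section
\begin{equation}\label{eq:weights}
(r_1d_1,r_2d_2,r_3d_3)\in(V')^3/\text{diagonal}
\end{equation}
over $E\times\Delta$. We call the class of this section the \emph{coincidence class}. Permuting the $d_i$, or changing all their signs, changes it only by an isomorphism of the twisting bundle.

Near a zero, the components of \eqref{eq:weights} along $d_3$ determine the weights transversally. So the coincidence class is also the class of the section of $d_3^\perp\oplus d_3^\perp$ given by projecting $d_1$ and $d_2$. This section is taken on the set where $d_1$ and $d_2$ have positive inner product with $d_3$.

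Let $\tilde\Fl\to B$ be the bundle of orthonormal pairs $(u,n)$ in $V$. Let $\Fl$ be its quotient by $(u,n)\sim(-u,n)$. It maps to $\PV$ by taking the line through $u$, and we pull back $\ell$ and $\xi$ to $\Fl$. Put $a(\phi)=u\cos\phi+n\sin\phi$.

\begin{defn}
Let $g\colon S(V)\to S(V')$ be any fibrewise odd map. Then $\Psi(g)\in\omega^0(\Fl;\xi)$ is the coincidence class of
\[
d_1=g(a(\phi_1)),\qquad d_2=-g(a(\phi_2)),\qquad d_3=-g(u)
\]
on the open triangle $0<\phi_1<\phi_2<\pi$.
\end{defn}

So $\Psi(g)$ counts the pairs $\phi_1<\phi_2$ with $g(a(\phi_1))=-g(u)$ and $g(a(\phi_2))=g(u)$. On each edge of the closed triangle, two of the $d_i$ are opposite. Hence the set of coincidences is compact, and $\Psi(g)$ depends only on the homotopy class of $g$ among odd maps. There are no coincidences where $g$ is a linear isometry.

Replacing $u$ by $-u$ sends $(\phi_1,\phi_2)$ to $(\pi-\phi_2,\pi-\phi_1)$ and $(d_1,d_2,d_3)$ to $(-d_2,-d_1,-d_3)$. The triangle and $\Delta$ each give the bundle $1+\ell$, and the target of \eqref{eq:weights} gives $V'\otimes(1+\ell)$. So the twisting is indeed $\xi$.

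\begin{prop}\label{prop:triangles}
Let $g$ be the direction map of $h$. If $\bar\delta=0$, then $\bar\Psi(g)=0$.
\end{prop}

\begin{proof}
Let $\mathbb H$ be the closed upper half-plane with the points $\pm1$ removed. For $(u,n)\in\tilde\Fl_y$ and $z\in\mathbb H$, take the possibly collinear triangle in $V_y$ with vertices
\[
c_1=-u,\qquad c_2=(\operatorname{Re}z)u+(\operatorname{Im}z)n,\qquad c_3=u .
\]
Translate and rescale it so that its perimeter has length 2 and centre of mass $0$. Its oriented sides are $J_1=(c_1,c_2)$, $J_2=(c_2,c_3)$ and $J_3=(c_3,c_1)$.

We pull the three sides apart. If $J_i$ has unit direction $a_i$, let $J_i(\rho)$ be the segment whose endpoints move linearly from those of $J_i$ to $(-a_i/2,a_i/2)$, as $\rho$ goes from $0$ to $1$. It keeps its direction and stays in $D_y$. Put
\[
d_i=h_y(\text{head of }J_i(\rho))-h_y(\text{tail of }J_i(\rho))\neq0 .
\]
The involution $(u,z)\mapsto(-u,-\bar z)$ exchanges $c_1$ and $c_3$, and sends $(d_1,d_2,d_3)$ to $(-d_2,-d_1,-d_3)$. So we have a coincidence problem on a bundle over $\Fl$ with fibre $\mathbb H\times[0,1]$.

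Its set of coincidences is compact. Indeed, as $z$ tends to $\pm1$ or $\infty$, one side shrinks to a point. The other two approach a unit segment centred at $0$ and its reverse, uniformly in $\rho$. So two of the $d_i$ become nearly opposite and stay away from zero.

We now list the boundary faces of $\mathbb H\times[0,1]$.

\begin{itemize}
\item \emph{The face $\rho=0$.} Here $d_1+d_2+d_3=0$, so there are no coincidences.

\item \emph{The face $\rho=1$.} Here $d_i$ is a positive multiple of $g(a_i)$. There are no coincidences for real $z$, since two of the $a_i$ are then opposite. The angles $\phi_1=\arg(z+1)$ and $\phi_2=\arg(z-1)$ identify the open half-plane with the open triangle, and $a_1=a(\phi_1)$, $a_2=-a(\phi_2)$, $a_3=-u$. So this face contributes $\Psi(g)$.

\item \emph{The strip $-1<z<1$.} The vertices are $-u/2$, $zu/2$ and $u/2$, and $J_3(\rho)$ is constant. Put
\[
\lambda(t)=h_y(tu/2),\qquad s=(1-\rho)z-\rho,\qquad t=(1-\rho)z+\rho .
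\]
The map $(z,\rho)\mapsto(s,t)$ identifies the open strip with $\{-1<s<t<1\}$. With $p=\lambda(-1)$ and $q=\lambda(1)$ we have
\[
d_1=\lambda(t)-p,\qquad d_2=q-\lambda(s),\qquad d_3=p-q .
\]
The coincidences are exactly the quadrisecants of $\lambda$. The second description of the coincidence class shows that this strip contributes the pullback of $\delta$.

\item \emph{The strips $z>1$ and $z<-1$.} These are exchanged by the involution, so they contribute the transfer from $\tilde\Fl$ of the class of one of them. Relabelling the vertices identifies that strip with the previous one. So its class is the pullback of $\delta$ to $\tilde\Fl$, up to an isomorphism of the twisting.
\end{itemize}

By (Z2) these contributions sum to zero. Pullbacks, transfers and isomorphisms of the twisting commute with the passage from $\omega$ to $\bar\omega$. So $\bar\delta=0$ implies $\bar\Psi(g)=0$.
\end{proof}

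\subsection{Straightening the direction map over the 3-skeleton}

Let $G^{\rm odd}$ be the space of odd self-maps of $S^3$, based at the identity. A homeomorphism $f$ of $\R^4$ has a direction map $g_f\in G^{\rm odd}$ and a one-point compactification $f^+\in\Omega^4S^4$.

\begin{lem}\label{lem:square}
If a class in $\pi_3\Top(4)$ maps to zero in $\pi_3(\Omega^4S^4,\mathrm{id})$, then it maps to zero in $\pi_3G^{\rm odd}$.
\end{lem}

\begin{proof}
Regard $S^3$ as the unit quaternions. Sending $g$ to the map $u\mapsto g(u)u^{-1}$ identifies $G^{\rm odd}$ with $\Map(\RP^3,S^3)$, based at the constant map. We show that the class is stably trivial, and then that stabilization loses nothing.

Put $L=\R^4\times(0,\infty)$. The map $((m,r),u)\mapsto(m-ru,m+ru)$ identifies $L\times S^3$ with the space of ordered pairs of distinct points of $\R^4$. Exchanging the two points becomes $u\mapsto-u$. One-point compactification gives
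\[
L^+\wedge S^3_+\cong(S^4\wedge S^4)/\text{diagonal}.
\]
Any $k\in\Omega^4S^4$ induces an equivariant self-map $N(k)$ of this space, by $k\wedge k$.

For a homeomorphism $f$, write $N(f^+)(l,u)=(\alpha_f(l,u),\beta_f(l,u))$. The map $\alpha_f\colon L\times S^3\to L$ is proper, and $\beta_f((0,\frac12),u)=g_f(u)$. Contract $L$ linearly to $(0,\frac12)$ in the argument of $\beta_f$ only. This is an equivariant homotopy from $N(f^+)$ to
\[
\alpha_f\wedge g_f\colon(l,u)\mapsto\alpha_f(l,u)\wedge g_f(u).
\]
It is continuous at the base point because $\alpha_f$ is proper. It is continuous in compact families of $f$, and it is constant when $f$ is the identity.

Let $f$ range over a based $S^3$-family for which $f^+$ is null homotopic. Then the family $N(f^+)$ is equivariantly null homotopic, and so is the family $\alpha_f\wedge g_f$. Composing with $S^3_+\to S^0$ gives an equivariant null homotopy of the family $\alpha_f$. Using it, we deform $\alpha_f\wedge g_f$ to $\mathrm{id}\wedge g_f$. So the family $\mathrm{id}\wedge g_f$ is equivariantly null homotopic too.

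Over each $u$, compose with the map $S^3_+\to S^3$ that multiplies on the right by $u^{-1}$ and sends the extra point to $1$. We conclude that the family $g_f$ becomes null homotopic in $\Map(\RP^3,\Omega^5\Sigma^5S^3)$.

It remains to see that $\pi_3\Map(\RP^3,S^3)=[S^3\wedge\RP^3_+,S^3]$ injects into the stable group. The top cell of $\RP^3$ splits off stably because $\RP^3$ is parallelizable, and three suspensions reach the stable range. So
\[
S^3\wedge\RP^3_+\simeq S^3\vee(S^4\cup_2e^5)\vee S^6 .
\]
Stabilization of $\pi_jS^3$ is bijective for $j=3,4,5$. For $j=6$ it is the injection $\Z/12\to\Z/24$ \cite{T}. The five lemma deals with the middle summand.
\end{proof}

\begin{prop}\label{prop:straight}
The direction map $g$ of $h$ is homotopic, through fibrewise odd maps, to one that is a linear isometry over $B^3$.
\end{prop}

\begin{proof}
Deform $(h_y)$ to be a linear isometry over $B^2$, and trivialize $V$ and $V'$ over the 3-cell. By Kister's theorem we may regard the family on this cell as a map $f\colon(D^3,S^2)\to(\Top(4),O(4))$. Since $\pi_2O(4)=0$, there is a map $A\colon D^3\to O(4)$ that agrees with $f$ on $S^2$. Then $A^{-1}f$ represents a class in $\pi_3\Top(4)$.

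The $J$-homomorphism $\pi_3SO(4)\to\pi_7S^4\cong\Z\oplus\Z/12$ is onto. Indeed, left multiplication by quaternions gives the Hopf map, and $\pi_3SO(3)$ maps onto the suspension of $\pi_6S^3$. So we can change $A$ on the interior of $D^3$ to make $(A^{-1}f)^+$ null homotopic.

By Lemma~\ref{lem:square}, $A^{-1}g_f$ is then null homotopic. Thus $g_f$ is homotopic to $A$ relative to $S^2$. Extend this homotopy over the 4-cell.
\end{proof}

\subsection{The degree on the top cell}

Replace $g$ by the map from Proposition~\ref{prop:straight}, and put $\Fl^3=\Fl|_{B^3}$. There are no coincidences over $B^3$. So $\Psi(g)$ lifts to a class
\[
\Psi_{\rm rel}\in\omega^0(\Fl,\Fl^3;\xi).
\]
The fibres of $\Fl$ are connected, so $H^4(\Fl,\Fl^3;\Z)\cong\Z$. Let $d\in\Z$ be the Hurewicz image of $\Psi_{\rm rel}$. To compute it, trivialize $V$ over the 4-cell, fix one pair $(u,n)$, and count coincidences over the cell.

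\begin{lem}\label{lem:p1}
Let $E$ be a Euclidean bundle of rank 4 over $S^4$, with a unit section $e$. Let $\mu_b\colon[0,\pi]\to S(E_b)$, for $b\in S^4$, be a continuous family of paths from $e$ to $-e$. Let $d$ be the algebraic number of triples $(b,\phi_1,\phi_2)$ with
\[
\phi_1<\phi_2,\qquad\mu_b(\phi_1)=-e,\qquad\mu_b(\phi_2)=e .
\]
Then $p_1(E)=\pm8d$.
\end{lem}

\begin{proof}
Let $\Omega\simeq\Omega S^3$ be the space of paths from the north pole to the south pole of $S^3$. Let $Y$ be its homotopy quotient by the group $SO(3)$ fixing the poles. The data give a map $S^4\to Y$. The meridians form a subspace $S^2\subset\Omega$, whose homotopy quotient is $BSO(2)$. Meridians contribute no triples. So the count is evaluation of a class in $H^4(Y,BSO(2);\Z)$.

The pair $(\Omega,S^2)$ is 3-connected. Hence $\pi_3Y=0$ and
\[
\pi_4Y\cong\pi_4(Y,BSO(2))\cong\pi_4(\Omega,S^2)\cong H_4(\Omega;\Z)\cong\Z .
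\]

We claim that the count is $\pm1$ on a generator. Take a family of loops, indexed by $S^2$ and based on the equator, that sweeps out $S^3$ once and meets the two poles on different loops. Map $S^2\times S^2$ to $\Omega$ by going from the north pole to the base point, running through two such loops, and going on to the south pole. There is exactly one triple, and it is transverse: the first loop meets the south pole and the second meets the north pole. This proves the claim.

Finally, the exact sequence
\[
\pi_4Y\to\pi_4BSO(3)\to\pi_3\Omega=\Z/2\to\pi_3Y=0
\]
shows that a generator of $\pi_4Y$ maps to twice a generator of $\pi_4BSO(3)$. A generator of $\pi_4BSO(3)$ has $p_1=\pm4$.
\end{proof}

\begin{prop}\label{prop:degree}
$d\equiv2\pmod4$.
\end{prop}

\begin{proof}
Over the boundary of the 4-cell, the linear isometry $g$ carries the trivialization of $V$ to a trivialization of $V'$. This defines a bundle $E$ over $S^4$. Apply Lemma~\ref{lem:p1} with $e=g(u)$ and $\mu(\phi)=g(a(\phi))$. It gives $p_1(E)=\pm8d$.

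The class of $(V-V',g)$ in $[B,G/O]$ is pulled back from $B/B^3=S^4$. It comes from an element $k\in\pi_4(G/O)\cong\Z$ whose underlying stable bundle is $\pm E$. The map $\pi_4(G/O)\to\pi_4BO$ is multiplication by 24, and a generator of $\pi_4BO$ has $p_1=\pm2$. So $p_1(E)=\pm48k$, and $d=\pm6k$.

The 4-cell of $B$ is attached to the 3-cell with degree 2, so even elements of $\pi_4(G/O)$ pull back to zero on $B$. By Lemma~\ref{lem:normal}, $k$ is odd.
\end{proof}

\subsection{The degree cannot be cancelled}

\begin{prop}\label{prop:mod4}
If $\bar\Psi(g)=0$, then $d\equiv0\pmod4$.
\end{prop}

\begin{proof}
By the exact sequence of the pair, $\bar\Psi_{\rm rel}$ is the coboundary of a class in $\bar\omega^{-1}(\Fl^3;\xi)$. Let $c\in H^3(\Fl^3;\Z)$ be the Hurewicz image of that class. The coboundary of $c$ is $d$, and $\Theta c=0$ by \eqref{eq:exact}.

Over $B^3=\RP^3$ we have $V\cong V'\cong\R^3\oplus\Lambda$, where $\Lambda$ is the nontrivial line bundle. The first and third basis vectors of $\R^3$, taken as $u$ and $n$, give a section of $\Fl^3\to B^3$. Let $m\in\Z$ be the value of $c$ on this section.

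The map $(\pm u,n)\mapsto n$ makes $\Fl^3$ a bundle over $S(V)|_{B^3}$ with fibre $\RP^2$. So it is an isomorphism on rational cohomology. Since $V|_{B^3}$ is not orientable, the fibre $S^3$ contributes nothing in degree 3. Hence
\[
H^3(\Fl^3;\Q)=H^3(B^3;\Q)=\Q .
\]
Rationally, then, $c$ is $m$ times the pullback of the fundamental class of $B^3$. That class has coboundary $\pm2$. So $d=\pm2m$, and we must show that $m$ is even.

Let $\Fl'\subset\Fl^3$ be the subspace where $n$ is the third basis vector. It is the projective bundle of $\R^2\oplus\Lambda$, it contains our section, and
\[
H^*(\Fl')=\F_2[x,\ell]/(x^4,\ \ell^3+x\ell^2).
\]
The kernel of $\Sq^1$ on $H^3(\Fl')$ is spanned by $x^3$ and $x^2\ell+x\ell^2$. The class $\ell$ vanishes on the section. So the mod 2 reduction of $c$ restricts on $\Fl'$ to
\[
m\,x^3+j\,(x^2\ell+x\ell^2)\qquad\text{for some }j\in\F_2 .
\]
Using \eqref{eq:w2}, we compute
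\begin{align*}
\Theta(x^2\ell+x\ell^2)&=(x^4\ell+x\ell^4)+(x^2+x\ell+\ell^2)(x^2\ell+x\ell^2)=0,\\
\Theta(x^3)&=x^3\ell^2 .
\end{align*}
The class $x^3\ell^2$ generates $H^5(\Fl')$. So $\Theta c=0$ forces $m$ to be even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nontrivial}]
Propositions~\ref{prop:degree} and~\ref{prop:mod4} show that $\bar\Psi(g)\neq0$. By Proposition~\ref{prop:triangles}, $\bar\delta\neq0$.
\end{proof}

\section{Distinguishing $\K(Q)$ from $\K(\RP^4)$ via a Relation in $H^4$}\label{sec:relation}

\subsection{The relation for $Q$}

\begin{prop}\label{prop:v}
There is a class $v\in H^2(\K_1(Q))$ with $v^2+w_2v=w_1^2w_2$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:nontrivial} and Lemma~\ref{lem:twovalues}, $\bar\delta$ is the image of $x^3\ell^2+x^4\ell$. Let $Z$ be a finite complex mapping to $\K_1(Q)$. By Proposition~\ref{prop:null} and the sequence \eqref{eq:exact}, there is a class $\tilde v\in H^3(\U_Z;\Z)$ with
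\begin{equation}\label{eq:upstairs}
\Theta\tilde v=x^3w_1^2+x^4w_1 .
\end{equation}
On $\U_Z$ we have $w_2(\xi)=x^2+xw_1+w_1^2=w_2+w_1^2$.

Write the reduction of $\tilde v$ as $v'+xv$, with $v'\in H^3(Z)$ and $v\in H^2(Z)$. We compare coefficients of $x$, using $x^2=w_1x+w_2$. The equation $\Sq^1\tilde v=0$ gives $\Sq^1v=w_1v$. Therefore
\[
\Sq^2\tilde v=\Sq^2v'+xv^2+x^2w_1v,
\]
and its coefficient of $x$ is $v^2+w_1^2v$. So the coefficient of $x$ on the left of \eqref{eq:upstairs} is
\[
v^2+w_1^2v+(w_2+w_1^2)v=v^2+w_2v .
\]
By \eqref{eq:powers}, the coefficient on the right is $(w_1^2+w_2)w_1^2+w_1^4=w_1^2w_2$.

Thus the equation has a solution on every finite subcomplex of a CW approximation to $\K_1(Q)$. The sets of solutions are finite and nonempty, so their inverse limit is nonempty. Cohomology with field coefficients is the inverse limit of the cohomology of the finite subcomplexes. This gives a solution on $\K_1(Q)$.
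\end{proof}

\subsection{The projective lines rule it out for $\RP^4$}

\begin{proof}[Proof of Theorem~\ref{thm:relation}]
For $Q$, take $a=w_2$ and use \eqref{eq:first} and Proposition~\ref{prop:v}.

For $\RP^4$, let $\zeta\in\F_4$ satisfy $\zeta^2+\zeta+1=0$, and let $t$ have degree 1. By \eqref{eq:Gr}, restriction to the projective lines gives a homomorphism of graded rings
\[
H^*(\K_1(\RP^4))\to H^*(\Gr)\to\F_4[t]/(t^5),\qquad w_1\mapsto t,\quad w_2\mapsto\zeta t^2 .
\]
A solution of \eqref{eq:system} would map to $(\alpha t^2,\beta t^2)$, where $\alpha,\beta\in\F_4$ satisfy
\[
\alpha^2+\alpha+1=0,\qquad\beta^2+\alpha\beta+\alpha=0 .
\]
The first equation gives $\alpha\notin\F_2$. The second says that $y=\beta/\alpha$ satisfies $y^2+y=\alpha^{-1}$. But $y^2+y\in\F_2$ for every $y\in\F_4$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ring $H^*(\K)$ is the product of $H^*(\K_0)$ and $H^*(\K_1)$. An isomorphism of graded rings preserves the primitive idempotents in degree 0, so it matches up the factors. By Lemma~\ref{lem:H1} it takes $H^*(\K_1(Q))$ to $H^*(\K_1(\RP^4))$, and $w_1$ to $w_1$. It would then carry a solution of \eqref{eq:system} to a solution, contradicting Theorem~\ref{thm:relation}.
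\end{proof}

\begin{rem}
For a Postnikov truncation $X\to\tau_{\leq3}X$, the induced map is bijective on $H^1$ and $H^2$ and injective on $H^4$. So solvability of \eqref{eq:system} depends only on the 3-type, and already the 3-types of $\K(Q)$ and $\K(\RP^4)$ differ.
\end{rem}

\section{Future Goals}

\subsection{Parametrized knots}

Theorem~\ref{thm:main} implies that $\Emb(S^1,Q)$ and $\Emb(S^1,\RP^4)$ are not equivalent as spaces with an action of $O(2)$. However, the class $x^3\ell^2+x^4\ell$ vanishes on the unit tangent bundle, where $\ell$ is trivial. So our argument says nothing once the action is forgotten. Are the two spaces homotopy equivalent?

\subsection{Orientable manifolds}

The proof uses the nonorientability of $Q$ twice: the top cell is attached with degree 2, and the smooth normal invariant of a homeomorphism is nonzero. Between our example and the theorem of Knudsen and Kupers lies the case of orientable 4-manifolds with nontrivial fundamental group. Can two homeomorphic manifolds of this kind have different spaces of knots?

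\end{document}
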